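\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[Area-preserving minimizers]{Partial regularity and Euler-Lagrange
equations for area-preserving minimizers of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

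\begin{document}

\begin{abstract}
We prove that every area-preserving local minimizer of a smooth, strongly
quasiconvex planar elastic energy of power growth is $C^\infty$ on an open
set of full measure. On this set the hydrostatic pressure is smooth and the
Euler-Lagrange equations hold classically. The minimizer is only assumed to
have finite energy. In particular, the result covers all $W^{1,2}$
minimizers for the Neo-Hookean material. The proof rests on a gluing theorem
for area-preserving Sobolev maps, which yields a Caccioppoli inequality
under the constraint $\det\na u=1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^2$ be a bounded open set occupied by an incompressible
elastic body, and let $m\geq2$. Given a smooth function $L$ on $2\times2$
matrices, consider the energy
\[
E[w]:=\int_\Om L(\na w)\,dx
\]
on the class of area-preserving deformations
\[
\mathcal A:=\{w\in W^{1,m}(\Om,\R^2):\ \det\na w=1\ \text{a.e.}\}.
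\]
A map $u\in\mathcal A$ is a {\it local minimizer} if $E[u]\leq E[w]$ whenever
$w\in\mathcal A$ and $w-u$ has compact support in $\Om$. Put
$\Phi(t):=t^2+t^m$. Throughout, $L$ satisfies the growth condition
\begin{equation}\label{growth}
|L(P)|+|P^tDL(P)|\leq\Lambda(1+|P|^m),\qquad P\in SL(2),
\end{equation}
and is {\it strongly quasiconvex} among area-preserving maps. That is, for
some $\lambda>0$,
\begin{equation}\label{qc}
\int_B\big(L(\na w)-L(A)\big)\,dx\geq\lambda\int_B\Phi(|\na w-A|)\,dx
\end{equation}
for all discs $B$, all $A\in SL(2)$, and all area-preserving
$w\in W^{1,m}(B,\R^2)$ with $w-Ax$ compactly supported in $B$. Both
conditions hold with $m=2$ if $L$ is uniformly convex and $D^2L$ is bounded,
for instance for the Neo-Hookean energy $|P|^2$. For general $m$ an example
is $(1+|P|^2)^{m/2}$.

\medskip
Minimizers of polyconvex energies were constructed by Ball \cite{Ba1}.
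Whether they solve the equilibrium equations, and whether they are smooth
outside a small set, are basic questions of the theory; see
\cite{Ba2}, \cite{CK}. We prove the following.

\begin{enumerate}
\item[({\bf I})] An area-preserving map which is $W^{1,m}$-close to the
identity can be glued to the identity across an annulus, keeping the
constraint, at a small cost in energy. (Theorem \ref{glue})
\smallskip
\item[({\bf II})] Local minimizers satisfy a Caccioppoli inequality on discs
where they are close to an affine map. (Theorem \ref{cacc})
\smallskip
\item[({\bf III})] Every local minimizer $u$ has a locally H\"older
continuous gradient on an open set $\Om_0$ with $|\Om\setminus\Om_0|=0$.
(Theorem \ref{partial})
\smallskip
\item[({\bf IV})] The minimizer $u$ and its hydrostatic pressure $p$ are
$C^\infty$ in $\Om_0$, where they solve the Euler-Lagrange system
\begin{equation}\label{EL}
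\div\big[DL(\na u)-p\cof\na u\big]=0 .
\end{equation}
In the energy-momentum form, the system holds in all of $\Om$ with the same
$p$. (Theorem \ref{main}, the main result)
\end{enumerate}

Earlier results assume that the minimizer is better than the existence
theory provides. LeTallec and Oden \cite{LO} obtained the pressure, and
Bauman, Owen and Phillips \cite{BOP} obtained smoothness, for minimizers in
$W^{2,r}$ with $r>2$. Evans and Gariepy \cite{EG} proved partial
$C^{1,\alpha}$ regularity for minimizers that are Lipschitz and satisfy a
nondegeneracy condition. Chaudhuri and Karakhanyan \cite[Theorem 4.1]{CK}
derived \eqref{EL} in the sense of distributions for continuous injective
minimizers with $\na u,\cof\na u\in L^3_{\rm loc}$. For uniformly convex $L$
in the plane, they also showed that a $W^{1,3}$ minimizer with H\"older
continuous pressure is $C^{1,\alpha}$ on a dense open set
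\cite[Theorem 5.1]{CK}. Karakhanyan \cite{K1}, \cite{K2} later found further
sufficient conditions for regularity, among them sign conditions on the
pressure. A recent account of the subject is in \cite{BKV}.

None of these additional hypotheses is needed here. To our knowledge,
({\bf III}) and ({\bf IV}) are new even for $L(P)=|P|^2$. The exceptional set
can be nonempty (Remark \ref{sharp}). Our method is two-dimensional, whereas
\cite[Theorem 4.1]{CK} is stated in all dimensions. Also, we do not claim
that $p\cof\na u$ is integrable across the exceptional set.

\medskip
Once ({\bf I}) is known, we follow the blow-up scheme of Evans \cite{Ev}.
The obstacle to that scheme is that the usual comparison map
$\zeta u+(1-\zeta)\id$ violates the constraint, and may even reverse
orientation. We replace it by a construction from geometric topology. First
$u$ is made periodic by the wrapping, or furling, device of Edwards and
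Kirby \cite{EK} and Siebenmann \cite{Si}. The periodic map is then lifted to
the hyperbolic plane where, as in Sullivan's work \cite{Su}, it tends to the
identity at infinity.

Two difficulties arise for maps of finite energy. The first is that furling
composes $u$ with $u^{-1}$, while $W^{1,m}$ is not closed under composition.
We insert random area-preserving maps between the factors. Averaging
arguments are familiar for constrained Sobolev maps (see \cite{HL}), but here
the random map must also equal the identity where two factors are to cancel
(Lemma \ref{generic}). The second difficulty is that the construction
perturbs the Jacobian. We correct it by a bi-Lipschitz change of variables,
obtained from an estimate of Bourgain and Brezis \cite{BB1}, \cite{BB2}.

\medskip
Section 2 contains the correction of the Jacobian. Statements
({\bf I})--({\bf IV}) are proved in Sections 3--6 respectively. We write
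$B_r=B(0,r)$, and $\M$ is the Hardy-Littlewood maximal operator. The
divergence of a matrix field is taken by rows. Constants $C$ may change from
one occurrence to the next and may depend on $m$ and $L$. Other dependence is
stated or shown by a subscript.

\section{Lipschitz solutions of $\det\na\phi=1+f$}

Let $D=B_s\setminus\overline B_r$ and $d(x)=\dist(x,\pa D)$. Denote by $X$
the Banach algebra of functions in $W^{1,2}_{\rm loc}(D)$ with finite norm
\[
\|f\|_X:=\|f\|_{L^\infty(D)}+\sup_{x\in D}\|\na f\|_{L^2(B(x,d(x)/2))}.
\]

\begin{theorem}\label{jac}
There are $\e,C>0$, uniform for $s/r$ in compact subsets of $(1,\infty)$,
with the following property. If $\|f\|_X\leq\e$ and $\int_Df=0$, then there is
a bi-Lipschitz map $\phi$ of $\R^2$, equal to the identity outside $D$, with
\[
\det\na\phi=1+f\ \text{ in }D,\qquad\|\na\phi-I\|_\infty\leq\tfrac12,\qquad
\|\na\phi-I\|_2\leq C\|f\|_2 .
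\]
\end{theorem}

We begin with the linear problem in a disc. The first step of the next proof
is an estimate of Bourgain-Brezis type \cite{BB2}. We include a proof by the
Fourier method of \cite{BB1}, \cite{Ma}.

\begin{lemma}\label{bb}
Let $f\in W^{1,2}\cap L^\infty(\R^2)$ be supported in $B_1$, with $\int f=0$.
Then $f=\div v$ for a field $v$ supported in $B_2$ such that
\begin{equation}\label{bbest}
\|\na v\|_2\leq C\|f\|_2,\qquad
\|\na v\|_\infty+\|\na^2v\|_2\leq C\big(\|f\|_\infty+\|\na f\|_2\big).
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1: Symmetric fields.}
Let $Y$ be the Banach space of continuous symmetric matrix fields $S$ on
$\R^2$ which vanish at infinity and have $\na S\in L^2$, normed by
$\|S\|_\infty+\|\na S\|_2$. We claim that $\div:Y\to L^2(\R^2,\R^2)$ is onto.
By duality it suffices to show that $\|\psi\|_2\leq C$ whenever
$\psi\in L^2$ and $\|\div^*\psi\|_{Y^*}\leq1$.

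By the Hahn-Banach theorem, the symmetric gradient of such a $\psi$ is
\[
e(\psi)=\mu+\pa_1h_1+\pa_2h_2,
\]
where $\mu$ is a symmetric matrix measure of mass at most $C$ and
$\|h\|_2\leq C$. Put $\omega=\xi^\perp/|\xi|$. Since
$\omega\cdot\widehat{e(\psi)}(\xi)\,\omega=0$, we have
$|\omega\cdot\hat\mu\,\omega|\leq C|\xi||\hat h|$.

On complex symmetric matrices the Hermitian form
$Q(K):=\fint_{\mathbb S^1}|\omega\cdot K\omega|^2d\omega$ is positive
definite. Each coefficient $k(\xi)$ of the form
$Q(K)-|\omega\cdot K\omega|^2$ is smooth, homogeneous of degree zero, and has
mean zero on $\mathbb S^1$. Hence the Fourier transforms of the truncated
kernels $k(\xi)|\xi|^{-2}1_{\{a<|\xi|<b\}}$ are bounded uniformly in $a,b$
\cite[Chapter II]{St}. Integrating them against products of two entries of
$\mu$ gives
\[
\int_{a<|\xi|<b}\big(Q(\hat\mu)-|\omega\cdot\hat\mu\,\omega|^2\big)
\frac{d\xi}{|\xi|^2}\leq C .
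\]
Thus $\int|\hat\mu|^2|\xi|^{-2}\leq C$. As
$|\xi||\hat\psi|\leq C|\widehat{e(\psi)}|$, the claim follows.

\step{Step 2: A solution in the plane.}
Let $\mathsf R$ be the rotation by $\pi/2$. A matrix field $K$ is a gradient
exactly when $\div(K\mathsf R)=0$. By Step 1 and the open mapping theorem,
there is $S\in Y$ with $\div S=\div(\frac12f\mathsf R)$ and
$\|S\|_Y\leq C\|\na f\|_2$. Then $K=\frac12fI+S\mathsf R$ is a gradient with
trace $f$. Assume $f\neq0$, let $\rho_\delta$ be a mollifier at the scale
$\delta=\|f\|_2/\|\na f\|_2$, and set
\[
\na v':=K-K*\rho_\delta+(\na^2\Delta^{-1}f)*\rho_\delta,\qquad
\int_{B_2}v'=0.
\]
Then $\div v'=f$. Moreover $v'$ satisfies \eqref{bbest}, because
\[
\|K-K*\rho_\delta\|_2\leq C\delta\|\na f\|_2,\qquad
\|(\na^2\Delta^{-1}f)*\rho_\delta\|_\infty\leq C\delta^{-1}\|f\|_2 .
\]

\step{Step 3: Localization.}
In $B_2\setminus\overline B_1$ the field $v'$ is divergence free and has zero
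flux, so $v'=\na^\perp\psi$ with $\psi$ of mean zero. Take
$\zeta\in C_0^\infty(B_2)$ equal to $1$ near $\overline B_1$. Let $v=v'$ in
$B_1$ and $v=\na^\perp(\zeta\psi)$ outside. Poincar\'e's inequality shows
that \eqref{bbest} persists.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{jac}]
{\bf Step 1: The linear equation.}
We show that each $f\in X$ of mean zero is the divergence of a Lipschitz
field $v$, vanishing outside $D$, with
\begin{equation}\label{lin}
\|\na v\|_X\leq C\|f\|_X,\qquad\|\na v\|_2\leq C\|f\|_2 .
\end{equation}
We decompose $f$ along chains of Whitney discs, as in \cite{DRS}. Choose
discs $B^i=B(x_i,d(x_i)/10)$ such that the $\frac1{100}B^i$ cover $D$ and the
$2B^i$ have bounded overlap. Arrange them in a tree with root $0$ as follows.
If $d(x_i)<(s-r)/4$, move $x_i$ radially away from the nearer boundary circle
by $d(x_i)/20$, and choose the parent $i'$ so that $\frac1{100}B^{i'}$
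contains the resulting point. Then $d(x_{i'})\geq1.04\,d(x_i)$. The boundedly
many remaining discs are joined to the root through neighbouring ones. In
this way $B^i\cap B^{i'}$ contains a disc of radius comparable to $d(x_i)$,
and all descendants of $B^i$ lie in $CB^i$.

Let $\chi_i$ be a partition of unity subordinate to the $B^i$. For $i\neq0$
let $\beta_i$ be a bump function of integral one in $B^i\cap B^{i'}$. Both
are taken with the usual scaled bounds. Let $a_i$ be the sum of
$\int\chi_jf$ over $i$ and all its descendants. Then $a_0=0$ and
$|a_i|\leq\int_{CB^i}|f|$, where $f$ is extended by zero. The functions
\[
f_i:=\chi_if-a_i\beta_i+\sum_{j'=i}a_j\beta_j
\]
are supported in $B^i$, have mean zero, and add up to $f$. They satisfy
\[
|f_i|\leq C\M f,\qquad\|f_i\|_\infty+\|\na f_i\|_2\leq C\|f\|_X .
\]
The bounds \eqref{bbest} are scale invariant, so Lemma \ref{bb} gives fields
$v_i$ supported in $2B^i$ with $\div v_i=f_i$. Their sum $v$ satisfies
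\eqref{lin}, by bounded overlap and the $L^2$ bound for $\M$. Also
$|v|\leq C\|f\|_X\,d$, so its extension by zero is Lipschitz.

\step{Step 2: Iteration.}
Start from $v_0=0$. Given $v_k$, put $g_k=f-\div v_k-\det\na v_k$, which has
mean zero. Solve $\div z_k=g_k$ by Step 1 and let $v_{k+1}=v_k+z_k$. Then
\[
g_{k+1}=-\cof\na v_k:\na z_k-\det\na z_k .
\]
If $\|f\|_X$ is small, induction gives
\[
\|\na v_k\|_X\leq2C\|f\|_X,\quad\|g_k\|_X\leq2^{-k}\|f\|_X,\quad
\|g_k\|_2\leq2^{-k}\|f\|_2 .
\]
The map $\phi=\id+\sum z_k$ has the required properties.
\end{proof}

\section{Gluing of area-preserving maps}

Write $\varphi(P):=\Phi(|P-I|)$ and
\[
\E_1(u;W):=\int_W\varphi(\na u)\,dx,\qquad
\E_0(u;W):=\int_W|u-x|^2\,dx .
\]

\begin{theorem}\label{glue}
For every $\theta>0$ there are $\e,C_\theta>0$ with the following property.
Let $u\in W^{1,m}(B_2,\R^2)$ be area-preserving, with
$\E_1(u;B_2)+\E_0(u;B_2)\leq\e$. Then there are radii $1<r<s<2$ and
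area-preserving maps $u^\pm\in W^{1,m}(B_2,\R^2)$ such that
\[
u^+=\id,\ \ u^-=u\ \text{ in }B_r,\qquad
u^+=u,\ \ u^-=\id\ \text{ in }B_2\setminus B_s,
\]
and each of the maps $w=u,\,u^+,\,u^-$ satisfies
\begin{equation}\label{glueest}
\E_1(w;B_s\setminus B_r)\leq\theta\,\E_1(u;B_2)+C_\theta\,\E_0(u;B_2).
\end{equation}
\end{theorem}

We first recall some facts about a planar map $u\in W^{1,2}_{\rm loc}$ with
$\det\na u\geq\frac12$ a.e. It is continuous and open \cite{IS}. It satisfies
the area formula, and for a disc $B$ compactly contained in its domain,
$\deg(u,B,y)$ is the number of preimages of $y$ in $B$ for a.e.
$y\notin u(\pa B)$ \cite[Chapter 5]{FG}. If $u$ is injective, then
$u^{-1}\in W^{1,2}_{\rm loc}$ and $\na u^{-1}\circ u=(\na u)^{-1}$ \cite{HK}.
In that case, if $F\in W^{1,2}_{\rm loc}$ is continuous, then
\begin{equation}\label{chain}
F\circ u\in W^{1,1}_{\rm loc},\qquad\na(F\circ u)=(\na F\circ u)\na u .
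\end{equation}
To see this, mollify $F$ and note that composition with $u$ is bounded on
$L^2$.

We shall also use the elementary relations
\begin{equation}\label{prod}
\begin{gathered}
\varphi(PQ)\leq C\big(\varphi(P)+\varphi(Q)+\varphi(P)\varphi(Q)\big),\\
\varphi(P^{-1})=\varphi(P)\quad\text{if }\det P=1 .
\end{gathered}
\end{equation}
Next, let $g$ be a change of coordinates with $|\na g|+|\na^2g|\leq C\ell$ and
$|(\na g)^{-1}|\leq C/\ell$. Let $w$ move points by at most a small multiple
of $\ell$, and put $\hat w=g^{-1}\circ w\circ g$. Then $|\hat w-\id|$ is
comparable to $\ell^{-1}|w-\id|\circ g$, and differentiating
$g\circ\hat w=w\circ g$ gives
\begin{equation}\label{conj}
\begin{split}
|\na\hat w-I|&\leq C\big(|\na w-I|\circ g+|\hat w-\id|\big),\\
|\na w-I|\circ g&\leq C\big(|\na\hat w-I|+|\hat w-\id|\big).
\end{split}
\end{equation}
Finally, for $|\xi|\leq1$ there is an area-preserving diffeomorphism
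$T_\xi$, depending smoothly on $\xi$, with
\begin{equation}\label{push}
T_\xi=\id+\xi\ \text{ in }B_2,\quad T_\xi=\id\ \text{ off }B_4,\quad
\|T_\xi-\id\|_{C^1}\leq C|\xi| .
\end{equation}
It is the time-one map of the field obtained by cutting off the stream
function of the constant field $\xi$ in $B_4\setminus B_3$.

The proof of Theorem \ref{glue} needs three lemmas.

\begin{lemma}\label{unif}
Let $K$ be a compact subset of an open set $W$, and let $\eta>0$. If
$\det\na u\geq\frac12$ and $\|u-\id\|_{W^{1,2}(W)}$ is small enough, in terms
of $K,W,\eta$, then $|u-\id|\leq\eta$ on $K$ and $u$ is injective on $K$.
\end{lemma}

\begin{proof}
Fix a small $\rho\leq\eta/3$ and let $x\in K$. By Fubini's theorem and the
one-dimensional Sobolev inequality, $|u-\id|\leq\rho$ on some circle
$\pa B(x,t)$ with $\rho<t<2\rho$. As $u$ is open, the maximum of
$|u(\cdot)-x|$ over $\overline B(x,t)$ is attained on that circle. So
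$|u(x)-x|\leq3\rho$.

We may assume that $\eta$ is small and that this bound holds on the
$10\eta$-neighbourhood of $K$. Then $\deg(u,B(x,10\eta),\cdot)=1$ near $u(x)$.
If $u(x')=u(x)$ with $x'\in K$ and $x'\neq x$, then $|x-x'|\leq2\eta$. By
openness all points near $u(x)$ would have two preimages in $B(x,10\eta)$,
which is impossible.
\end{proof}

By scaling and Poincar\'e's inequality, the lemma gives an absolute constant
$\e_*>0$ with this property. If $U=\id+w\in W^{1,2}_{\rm loc}(\R^2,\R^2)$ and
$\det\na U\geq\frac12$, then
\begin{equation}\label{goodpt}
\M(|\na w|^2)(y)\leq\e_*\ \Longrightarrow\
|w(x)-w(y)|\leq\tfrac14|x-y|\ \text{ for all }x .
\end{equation}

For an integer $N\geq1$ let $\mathcal C=(\R/N\Z)\times\R$. A map of
$\mathcal C$ close to the identity is identified with its lift to $\R^2$
close to the identity. In the rest of this section, {\it constants without a
subscript $N$ do not depend on $N$}.

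\begin{lemma}[\bf General position]\label{generic}
There are absolute constants $\kappa_0,C>0$ with the following property. Let
$f,h\geq0$ be integrable Borel functions on $\mathcal C$, and let
$0<\kappa\leq\kappa_0$. Then there are $t_0\in(-3,-2)$ and an area-preserving
bi-Lipschitz map $b$ of $\mathcal C$, equal to the identity outside
$\{t_0<y_2<5\}$, such that $|b-\id|+|\na b-I|\leq C\kappa$ and
\begin{equation}\label{genest}
\int_{\{t_0<y_2<4\}}f(y)\,h(b(y))\,dy\leq C\kappa^{-2}\|f\|_1\|h\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\|h\|_1=1$. Put $\bar h(t)=\int_0^Nh(s,t)\,ds$. For a suitable
absolute $C_0$, the closed set $G=\{\M\bar h\leq C_0\}$ satisfies
$|\R\setminus G|\leq\frac12$. With $d(t)=\dist(t,G)$ we have
\begin{equation}\label{hbar}
\bar h\leq C_0\ \text{ a.e. on }G,\qquad
\int_{t-d(t)}^{t+d(t)}\bar h\leq Cd(t)\ \text{ for }t\notin G .
\end{equation}

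Cover $\{y_2\notin G\}$ by Whitney discs $B^i=B(y^i,r_i)$ with
$r_i=d(y^i_2)/100$. They can be chosen to split into an absolute number $n$
of families, in each of which the discs $4B^i$ are disjoint. For $|\xi|\leq1$,
let $\beta^j_\xi$ be the rescaled copy of $T_{\kappa\xi}$ on every disc $4B^i$
of the $j$-th family, and the identity elsewhere. Let
\[
\beta=\beta^n_{\xi_n}\circ\dots\circ\beta^1_{\xi_1},
\]
where the $\xi_j$ are independent and uniformly distributed in $B_1$. This
map is bi-Lipschitz, preserves area, and satisfies
\[
|\na\beta-I|\leq C\kappa,\qquad|\beta(y)-y|\leq C_1\kappa\,d(y_2).
\]

Let $y\in B^i$, where $B^i$ is in the $j$-th family. If $\kappa_0$ is small,
the first $j-1$ factors keep $y$ in $2B^i$. The $j$-th factor then
distributes it uniformly over a disc of radius $\kappa r_i$, and the later
factors preserve area. Conditioning on all the variables except $\xi_j$, we
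see that the law of $\beta(y)$ has density at most $C(\kappa d(y_2))^{-2}$.
Hence
\[
\mathbb E\,h(\beta(y))\leq\frac{C}{(\kappa d(y_2))^2}
\int_{B(y,C_1\kappa d(y_2))}h .
\]
Integrating in $y_1$ and using \eqref{hbar}, with $C_1\kappa_0\leq1$, we get
\begin{equation}\label{line}
\int_0^N\mathbb E\,h(\beta(s,t))\,ds\leq C/\kappa
\end{equation}
for $t\notin G$. This also holds for a.e. $t\in G$, where $\beta(s,t)=(s,t)$.

Fix $t_*\in G\cap(4,5)$ and a smooth function $\zeta$ equal to $1$ on
$(-\infty,4]$ and to $0$ on $[5,\infty)$. Choose $t_0$ uniformly in
$G\cap(-3,-2)$, independently of $\beta$, and consider the shear
\[
\tau(y)=\big(y_1+\kappa\zeta(y_2)(y_2-t_0)_+,\ y_2\big).
\]
Let $b=\beta\circ\tau$ on $\{t_0<y_2<t_*\}$ and $b=\tau$ elsewhere. Since
$\beta$ fixes the lines $y_2=t_0$ and $y_2=t_*$ pointwise, $b$ is an
area-preserving bi-Lipschitz map with the stated bounds. The expectation of
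the left side of \eqref{genest} is at most
\[
2\int_{\mathcal C}f(y)\int_{-3}^{-2}
\mathbb E\,h\big(\beta(y_1+\kappa(y_2-t_0),y_2)\big)\,dt_0\,dy .
\]
By \eqref{line} this is at most $C\kappa^{-2}\|f\|_1$. So some realization
satisfies \eqref{genest}.
\end{proof}

Let $Z=\frac12\Z\times(\frac12+\Z)$ and $\delta(x)=\dist(x,Z)$. Let
$\T=\R^2/(N\Z\times16\Z)$. Functions on $\T$ are regarded as periodic
functions on $\R^2$.

\begin{lemma}[\bf A branched covering]\label{cover}
There are a strip $\mathbb H=\R\times(-H,H)$ and a continuous map
$\Pi:\mathbb H\to\R^2$, both independent of $N$, with the following
properties. Here $d(z)=H-|z_2|$.
\begin{enumerate}
\item[(a)] $\Pi(z+e_1)=\Pi(z)+e_1$, and $\Pi=\id$ near $\{z_2=0\}$. The set
$\Pi^{-1}(Z)$ is discrete, and $\Pi$ is a smooth orientation-preserving
covering over $\R^2\setminus Z$.
\item[(b)] Let $x=\Pi(z)\notin Z$, let $\Psi$ be the branch of $\Pi^{-1}$ on
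$B(x,\delta(x)/2)$ with $\Psi(x)=z$, and let $\nu=\log\det\na\Psi$. On this
disc,
\begin{gather*}
|\na\Psi|+\delta(x)|\na^2\Psi|\leq Cd(z),\qquad
|(\na\Psi)^{-1}|\leq C/d(z),\\
|\na\nu|+\delta(x)|\na^2\nu|\leq C .
\end{gather*}
\item[(c)] For every measurable $k\geq0$ on $\T$ and every $z\in\mathbb H$,
\[
\int_{B(z,d(z)/2)}k\circ\Pi\leq Cd(z)^2\int_\T k,\qquad
\int_{(0,N)\times(-H,H)}k\circ\Pi\leq C\int_\T k .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Slit two copies of $\R^2/\Z^2$ along $[0,\frac12]\times\{\frac12\}$ and glue
them crosswise. This gives a closed surface $\Sigma$ of genus two and a
double covering $\Sigma\to\R^2/\Z^2$ branched over the two points of
$Z/\Z^2$. Give $\Sigma$ the smooth structure in which the covering is a local
diffeomorphism away from the branch points, and is the winding map
$re^{i\vartheta}\mapsto re^{2i\vartheta}$ in a chart of radius $\frac15$ about
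each of them.

The circle $x_2=0$ lifts to an essential simple closed curve $\Gamma$ in the
first copy. In any hyperbolic metric $\Gamma$ is isotopic to a simple closed
geodesic, so we can choose the metric to make $\Gamma$ a geodesic. The
universal cover of $\Sigma$ is then conformally a strip $\mathbb H$ whose axis
covers $\Gamma$, with deck transformation $z\mapsto z+e_1$. Its metric is
\[
\frac{\pi\,|dz|}{2H\cos(\pi z_2/2H)},
\]
which is comparable to $|dz|/d(z)$. Near $\Gamma$ we now have two systems of
collar coordinates, one from $\mathbb H$ and one from the torus. We orient
them alike. By uniqueness of tubular neighbourhoods, they agree near $\Gamma$
after the metric is pulled back by a diffeomorphism of $\Sigma$. Let $\Pi$ be
the lift of $\mathbb H\to\Sigma\to\R^2/\Z^2$ which fixes $0$. Then (a) holds.

Consider a compact family of smooth parametrizations of discs in $\Sigma$.
Their lifts $\Theta$ to $\mathbb H$ have uniformly bounded derivatives, and
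uniformly invertible differentials, with respect to the hyperbolic metric.
In Euclidean terms, for any $z$ in the image of $\Theta$,
\[
|\na^j\Theta|\leq Cd(z)\quad(1\leq j\leq3),\qquad
|(\na\Theta)^{-1}|\leq C/d(z).
\]
If $\delta(x)\geq\frac1{10}$, then $\Psi$ is such a lift. If
$\delta(x)<\frac1{10}$, then $\Psi=\Theta\circ\omega$, where $\Theta$ lifts
one of the two charts at the branch points, and $\omega$ is a branch of the
inverse winding map centred at the nearest point of $Z$. Since $\omega$ is
homogeneous of degree one and has constant Jacobian $\frac12$, (b) follows.

The disc $B(z,d(z)/2)$ has bounded hyperbolic diameter. It therefore covers
$\R^2/\Z^2$ a bounded number of times, with Jacobian comparable to
$d(z)^{-2}$. Apply this to the $\Z^2$-periodic function
\[
\bar k=\sum_{i=0}^{N-1}\sum_{j=0}^{15}k(\cdot+(i,j)),
\]
whose integral over a unit square is $\int_\T k$. We obtain the first bound
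in (c), even with $\bar k\circ\Pi$ on the left. By (a), the second integral
in (c) is at most the integral of $\bar k\circ\Pi$ over $(0,1)\times(-H,H)$.
Summing the first bound over a Whitney covering of this set finishes the
proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{glue}]
The integer $N$ will be chosen large in terms of $\theta$, and then $\e$ small
in terms of $N$. We write $o(1)$ for quantities which tend to zero as
$\e\to0$ with $N$ fixed, uniformly in $u$.

\step{Step 1: Passage to a cylinder.}
Let $R=H+40$ and $S=\{|x_2|<R\}\subset\mathcal C$. The maps
\[
\cP(x)=\big(\rho^2\mp x_2/N\big)^{1/2}e^{2\pi ix_1/N}
\]
have constant Jacobian, and both send $S$ onto the same annulus
$B_s\setminus\overline B_r$. The upper sign will give $u^+$ and the lower
sign $u^-$. At least $N/C$ disjoint annuli of this form fit in
$B_{3/2}\setminus B_{5/4}$. So we can choose $\rho$ with
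\begin{equation}\label{pigeon}
\E_1(u;B_s\setminus B_r)\leq CN^{-1}\E_1(u;B_2).
\end{equation}
By Lemma \ref{unif}, $v=\cP^{-1}\circ u\circ\cP$ is well defined, injective and
area-preserving on $S$, and $\sup|v-\id|=o(1)$. Put
\[
E_0=\E_0(v;S),\qquad E_1=\E_1(v;S)+E_0 .
\]
By \eqref{conj} with $\ell=1/N$,
\begin{equation}\label{E01}
E_0\leq C_N\E_0(u;B_2),\qquad
E_1\leq CN\,\E_1(u;B_2)+C_N\E_0(u;B_2).
\end{equation}
If $E_1=0$, then $u=\id$ on the annulus and the theorem is trivial. So assume
$E_1>0$.

\step{Step 2: A periodic map.}
We construct a continuous map $U=\id+w$, with $w\in W^{1,m}(\T,\R^2)$, such
that $U=v$ on $\{-10<x_2<-6\}$ and, with $J=\det\na U$,
\begin{equation}\label{U}
\begin{gathered}
\E_1(U;\T)\leq CN^{3/4}E_1,\qquad
\int_\T\big(|w|^2+|\log J|^2\big)\leq CE_0,\\
\|w\|_\infty+\|\log J\|_\infty+\|\na\log J\|_{L^2(\T)}=o(1).
\end{gathered}
\end{equation}
All factors below are considered on $\{|x_2|<12\}$, where they are injective
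and move points by $o(1)$. Their compositions are considered on
$\{|x_2|<11\}$.

Let $v'(x)=v(x-16e_2)+16e_2$. Fix a diffeomorphism $\gamma$ of $\R$ with
$\gamma(t)=t-16$ for $t\leq-\frac12$ and $\gamma(t)=t$ for $t\geq\frac12$. Put
$g(x)=(x_1,\gamma(x_2))$ and $F=g^{-1}\circ v^{-1}\circ g$. Then
\begin{equation}\label{F}
\begin{gathered}
F=(v')^{-1}\ \text{ for }y_2\leq-1,\qquad F=v^{-1}\ \text{ for }y_2\geq1,\\
\det\na F(y)=\gamma'(y_2)/\gamma'(F_2(y)).
\end{gathered}
\end{equation}
By \eqref{prod} and \eqref{conj}, $\E_1(F)\leq CE_1$ and $\E_0(F)\leq CE_0$.

Apply Lemma \ref{generic} with
\[
f=\varphi(\na v')\circ(v')^{-1},\qquad h=\varphi(\na F),\qquad
\kappa^2=N^{-1/2}E_1,
\]
the functions being extended by zero. This gives $t_0$ and $b$. Let
$c=F\circ b\circ v'$, which is in $W^{1,1}_{\rm loc}$ by \eqref{chain}. Where
$v_2'\leq t_0$, we have $c=\id$ by \eqref{F}. On $\{t_0<v_2'<4\}$ we use
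\eqref{prod}, and estimate the product term by \eqref{genest} after the
substitution $y=v'(x)$. Thus
\begin{equation}\label{c}
\E_1\big(c;\{x_2<\tfrac72\}\big)\leq
C\big(N\kappa^2+E_1+\kappa^{-2}E_1^2\big)\leq CN^{1/2}E_1 .
\end{equation}
So $c$ is an injective $W^{1,m}$ map on this set, with Jacobian $1+o(1)$.

Now apply Lemma \ref{generic}, reflected in the line $y_2=0$, with
\[
f=1_{\{-4<y_2<3\}}\,\varphi(\na c)\circ c^{-1},\qquad h=\varphi(\na v),\qquad
\tilde\kappa^2=N^{-1/4}E_1 .
\]
We obtain $t_1\in(2,3)$ and a map $a$, equal to the identity outside
$\{-5<y_2<t_1\}$, for which \eqref{genest} holds on $\{-4<y_2<t_1\}$. The map
$v\circ a\circ c$ obeys the chain rule on $\{x_2<\frac72\}$, by \eqref{chain}.
It equals $b\circ v'$ where $c_2\geq t_1$, by \eqref{F}, and it equals
$v\circ a$ where $c_2\leq-4$. On the remaining set we use \eqref{prod},
\eqref{genest} and \eqref{c}. Altogether,
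\[
\E_1(v\circ a\circ c)\leq
C\big(N\tilde\kappa^2+N^{1/2}E_1+\tilde\kappa^{-2}N^{1/2}E_1^2\big)
\leq CN^{3/4}E_1 .
\]
Define
\[
U=(a\circ b)^{-1}\circ v\circ a\circ F\circ b\circ v' .
\]
The gradient of $(a\circ b)^{-1}$ is within $C\tilde\kappa$ of $I$, so $U$
satisfies the same bound. Moreover $U=v$ for $x_2\leq-6$ and $U=v'$ for
$x_2\geq6$. Hence the restriction of $U-\id$ to $\{|x_2|\leq8\}$ extends
periodically, and the extended map equals $v$ on $\{-10<x_2<-6\}$.

It remains to check the other bounds in \eqref{U}. Put $y=b\circ v'$, so that
$c=F\circ y$. Since $a$ and $b$ are uniformly bi-Lipschitz,
\begin{align*}
|U-\id|&\leq C|v\circ a\circ c-a\circ b|\\
&\leq C\big(|v-\id|\circ a\circ c+|F-\id|\circ y+|v'-\id|\big).
\end{align*}
This gives the bounds on $w$. By \eqref{F},
$\log J=\log\gamma'(y_2)-\log\gamma'(c_2)$. This function vanishes for
$1\leq|x_2|\leq8$, and it satisfies
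\begin{gather*}
|\log J|\leq C|F-\id|\circ y,\\
|\na\log J|\leq C\big(|\na y-I|+|\na c-I|+|F-\id|\circ y\big).
\end{gather*}
This proves \eqref{U}.

\step{Step 3: Fixing the branch values.}
We choose $x^0\in(0,1)\times(-8,-7)$ such that, with $y$ running over the
finite set $Z+x^0\subset\T$,
\begin{equation}\label{choice}
\begin{gathered}
\sum_y|w(y)|^2\leq C\int_\T|w|^2,\qquad\max_y\M(|\na w|^2)(y)\leq\e_*,\\
\sum_y\int_{B(y,1)}\frac{|w(x)-w(y)|^2}{|x-y|^2}\,dx\leq C\int_\T|\na w|^2 .
\end{gathered}
\end{equation}
The bounds on the two sums hold on average in $x^0$; for the second sum use
$\|w(\cdot+\xi)-w\|_2\leq|\xi|\|\na w\|_2$. The condition on the maximal
function fails only on a set of measure $o(1)$, by the weak type inequality.
So $x^0$ exists by Chebyshev's inequality. Translate coordinates so that
$x^0=0$. Then $S$ contains $\{-2\leq x_2\leq H+1\}$, and $U=v$ on
$\{|x_2|<1\}$.

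By \eqref{push} there is a periodic area-preserving diffeomorphism $T$ which
is the identity outside the disjoint discs $B(y,\frac15)$, $y\in Z$, is the
translation by $-w(y)$ on $B(y,\frac1{10})$, and satisfies
$\|T-\id\|_{C^1(B(y,1/5))}\leq C|w(y)|$. Put
$\tilde U=T\circ U=\id+\tilde w$. Then $\det\na\tilde U=J$, and $\tilde U=v$
near $\{x_2=0\}$. Also $\|\tilde w\|_\infty=o(1)$, and $\tilde w=w-w(y)$ on
$B(y,\frac1{20})$. From \eqref{goodpt}, \eqref{U} and \eqref{choice} we get
\begin{equation}\label{wt}
\begin{gathered}
|\tilde w|\leq\frac\delta4,\qquad\int_\T|\tilde w|^2\leq CE_0,\\
\int_\T\Big(\Phi(|\na\tilde w|)+\frac{|\tilde w|^2}{\delta^2}\Big)
\leq CN^{3/4}E_1 .
\end{gathered}
\end{equation}

\step{Step 4: Lifting to the hyperbolic plane.}
Let $0<z_2<H$ and $x=\Pi(z)\notin Z$. With $\Psi$ as in Lemma \ref{cover}(b),
define
\[
V(z)=\Psi(\tilde U(x)).
\]
This makes sense because $|\tilde w|\leq\delta/4$. Near $z$ we have
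$V=\Psi\circ\tilde U\circ\Pi$ with a single branch $\Psi$. Put $V(z)=z$ at the
other points with $z_2>0$, and $V=v$ for $z_2\leq0$. By Lemma \ref{cover}(a),
$V$ is well defined on $S$ and equals $v$ near $\{z_2=0\}$.

For $z$ and $x$ as above,
\begin{gather*}
\na V(z)=\na\Psi(\tilde U(x))\,\na\tilde U(x)\,\na\Psi(x)^{-1},\\
j(z):=\log\det\na V(z)=\log J(x)+\nu(\tilde U(x))-\nu(x).
\end{gather*}
Lemma \ref{cover}(b) therefore gives
\begin{align*}
|V(z)-z|&\leq Cd(z)|\tilde w(x)|,\\
|\na V(z)-I|&\leq C\big(|\na\tilde w|+|\tilde w|/\delta\big)(x),\\
|j(z)|&\leq C\big(|\log J|+|\tilde w|\big)(x),\\
d(z)|\na j(z)|&\leq
C\big(|\na\log J|+|\na\tilde w|+|\tilde w|/\delta\big)(x).
\end{align*}
The first bound shows that $\sup|V-\id|=o(1)$, and that $V$ is continuous at
the branch points and on the line $z_2=H$. Set $j=0$ outside $\{0<z_2<H\}$.
We integrate the four bounds by means of Lemma \ref{cover}(c), \eqref{U} and
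\eqref{wt}. This yields
\begin{equation}\label{V}
\begin{gathered}
\E_1(V;S)\leq CN^{3/4}E_1,\qquad\E_0(V;S)+\int_S|j|^2\leq CE_0,\\
\|j\|_\infty+\sup_{0\leq z_2<H}\|\na j\|_{L^2(B(z,d(z)/2))}=o(1).
\end{gathered}
\end{equation}
Isolated points are removable for bounded Sobolev functions. So below the
line $z_2=H$ we have $V\in W^{1,m}$ and $j\in W^{1,2}_{\rm loc}$. As $V$ is
continuous across that line, $V\in W^{1,m}(S)$.

\step{Step 5: Restoring the constraint.}
Let $\bar u=\cP\circ V\circ\cP^{-1}$ on $B_s\setminus\overline B_r$. It equals
$u$ near one boundary circle and the identity near the other, and we extend
it to $B_2$ accordingly. By \eqref{conj}, \eqref{V} and \eqref{E01},
\begin{align*}
\E_1(\bar u;B_s\setminus B_r)&\leq CN^{-2}N^{3/4}E_1\\
&\leq CN^{-1/4}\E_1(u;B_2)+C_N\E_0(u;B_2).
\end{align*}
The function $f=\det\na\bar u-1=e^{j\circ\cP^{-1}}-1$ vanishes outside the
annulus $D=\cP(\{-1<z_2<H\})$. Its integral is zero, because $\bar u$ agrees
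near $\pa B_2$ with an area-preserving map of $B_2$. By \eqref{V},
$\|f\|_X=o(1)$ and $\|f\|_2^2\leq C_N\E_0(u;B_2)$. For fixed $N$, the ratio of
the radii of $D$ stays in a compact subset of $(1,\infty)$.

For small $\e$, Theorem \ref{jac} now provides $\phi$ with
$\det\na\phi=\det\na\bar u$. The map $u^\pm=\bar u\circ\phi^{-1}$ is
area-preserving and equals $\bar u$ outside $D$. Since
$|\na\phi-I|\leq\frac12$,
\begin{align*}
\E_1(u^\pm;B_s\setminus B_r)
&\leq C\,\E_1(\bar u;B_s\setminus B_r)+C\|\na\phi-I\|_2^2\\
&\leq CN^{-1/4}\E_1(u;B_2)+C_N\E_0(u;B_2).
\end{align*}
Choose $N$ with $CN^{-1/4}\leq\theta$. Together with \eqref{pigeon}, this
proves \eqref{glueest}.
\end{proof}

\section{First variation of energy and a Caccioppoli inequality}

From now on $u\in\mathcal A$ is a local minimizer, and
$\sigma(P):=P^tDL(P)$. We obtain the pressure from flows of divergence free
fields, as in \cite{CK}. We let the flow act on the reference domain (compare
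\cite{Ba2}), so that $u$ need not be injective.

\begin{lemma}[\bf First variation]\label{first}
There is $q\in\mathcal D'(\Om)$ such that
\begin{equation}\label{esh}
\div\sigma(\na u)=\na q\quad\text{in }\mathcal D'(\Om).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_t$ be the flow of a divergence free field
$\xi\in C_0^\infty(\Om,\R^2)$, and let $Q_t=\na\phi_t\circ\phi_t^{-1}$. Then
$u\circ\phi_t$ is a competitor, and $E[u\circ\phi_t]=\int_\Om L(\na u\,Q_t)$.
We have
\[
\frac d{dt}L(PQ_t)=\sigma(PQ_t):Q_t^{-1}\dot Q_t ,
\]
so \eqref{growth} allows differentiation under the integral. Hence
$\int_\Om\sigma(\na u):\na\xi=0$. By de Rham's theorem, a distribution which
annihilates all divergence free test fields is a gradient
\cite[Chapter I, Proposition 1.1]{Te}.
\end{proof}

We define the {\it hydrostatic pressure} by
\begin{equation}\label{pressure}
p:=q-L(\na u)\in\mathcal D'(\Om).
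\end{equation}
It is determined up to a constant on each component of $\Om$. For
$A\in SL(2)$ we define the {\it excess}
\[
e(x,\rho,A):=\fint_{B(x,\rho)}\Phi(|\na u-A|).
\]

\begin{theorem}\label{cacc}
For every $M$ there are $\e_M,C_M>0$ with the following property. Let
$B(x,2\rho)\subset\Om$, and let $\ell$ be an affine map with gradient
$A\in SL(2)$, $|A|\leq M$. If
\[
e(x,2\rho,A)+\rho^{-2}\fint_{B(x,2\rho)}|u-\ell|^2\leq\e_M,
\]
then
\[
e(x,\rho,A)\leq\frac18\,e(x,2\rho,A)
+\frac{C_M}{\rho^2}\fint_{B(x,2\rho)}|u-\ell|^2 .
\]
\end{theorem}

\begin{proof}
By scaling we may take $x=0$ and $\rho=1$. Apply Theorem \ref{glue} to
$\ell^{-1}\circ u$, and let $w^\pm$ be the resulting maps composed on the left
with $\ell$. Put
\[
L_A(P)=L(P)-L(A)-DL(A):(P-A).
\]
By Taylor's formula and \eqref{growth}, $|L_A(P)|\leq C_M\Phi(|P-A|)$ on
$SL(2)$. Replacing $L$ by $L_A$ affects neither \eqref{qc} nor minimality.

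Let $W=B_s\setminus B_r$. Condition \eqref{qc} for $w^-$ gives
\[
\lambda\int_{B_1}\Phi(|\na u-A|)\leq\int_{B_r}L_A(\na u)+\int_WL_A(\na w^-).
\]
Comparison of $u$ with $w^+$ gives
\[
\int_{B_r}L_A(\na u)\leq\int_W\big(L_A(\na w^+)-L_A(\na u)\big).
\]
Adding these inequalities and using \eqref{glueest}, we find
\[
\int_{B_1}\Phi(|\na u-A|)\leq
C_M\theta\int_{B_2}\Phi(|\na u-A|)+C_MC_\theta\int_{B_2}|u-\ell|^2 .
\]
Here $C_M$ does not depend on $\theta$. Take $\theta=1/(32C_M)$.
\end{proof}

\section{Partial regularity of area-preserving minimizers}

Let $\Om_0$ be the set of points $x\in\Om$ for which $e(x,\rho_k,A_k)\to0$ for
some radii $\rho_k\to0$ and some bounded sequence $A_k\in SL(2)$.

\begin{theorem}\label{partial}
The set $\Om_0$ is open, $|\Om\setminus\Om_0|=0$, and
$u\in C^{1,1/2}_{\rm loc}(\Om_0,\R^2)$.
\end{theorem}

We first record the properties of the linearized system. Note that
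\[
D\sigma(A)[K]=K^tDL(A)+A^tD^2L(A)K .
\]

\begin{lemma}\label{linear}
Let $A\in SL(2)$ and $|A|\leq M$.
\begin{enumerate}
\item[(a)] Let $w\in W^{1,2}(B_1,\R^2)$ satisfy $\cof A:\na w=0$, and
$\int D\sigma(A)[\na w]:\na\xi=0$ for all divergence free test fields $\xi$.
Then $w$ is smooth, and $\|w\|_{C^2(B_{1/2})}\leq C_M\|w\|_{W^{1,2}(B_1)}$.
\item[(b)] Let $w\in C^{1,1/2}$ and $Q,F,g\in C^{0,1/2}$ have compact support
in $\R^2$ and satisfy
\[
\div\big(D\sigma(A)[\na w]-QI\big)=\div F,\qquad\cof A:\na w=g .
\]
Then $[\na w]_{1/2}+[Q]_{1/2}\leq C_M([F]_{1/2}+[g]_{1/2})$, where
$[\,\cdot\,]_{1/2}$ is the H\"older seminorm.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{qc}, written with $L_A$, to $A\phi_t$, where $\phi_t$ is the flow
of a divergence free test field $\xi$. Dividing by $t^2$ and letting $t\to0$
gives
\[
\int D^2L(A)(A\na\xi,A\na\xi)\geq2\lambda\int|A\na\xi|^2 .
\]
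Take $\xi=n^{-2}\na^\perp(\zeta(x)\cos(nk\cdot x))$ with a cut-off $\zeta$,
and let $n\to\infty$. We obtain
\begin{equation}\label{LH}
D^2L(A)\big(Ak^\perp\otimes k,Ak^\perp\otimes k\big)\geq c_M|k|^4,
\qquad k\in\R^2 .
\end{equation}

In (a), $A^{-1}w$ is divergence free, so $w=A\na^\perp\psi$. The term
$\int(\na w)^tDL(A):\na\xi$ vanishes after integration by parts, since
$\div\xi=0$. Testing with $\xi=\na^\perp\zeta$ then shows that $\psi$ solves a
homogeneous fourth order equation with constant coefficients, whose symbol is
the left side of \eqref{LH}. The interior estimates for this elliptic
equation give (a).

For (b), let $|k|=1$ and consider the symbol
\[
(a,b)\longmapsto\big(D\sigma(A)[a\otimes k]k-bk,\ A^{-1}a\cdot k\big),
\qquad(a,b)\in\R^2\times\R .
\]
If it vanishes at $(a,b)$, then $a$ is a multiple of $Ak^\perp$. The scalar
product of the first component with $A^{-1}a$ is
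$D^2L(A)(a\otimes k,a\otimes k)$. So $a=0$ by \eqref{LH}, and then $b=0$. The
symbol is therefore invertible. Consequently $(\na w,Q)$ is obtained from
$(F,g)$ by smooth Fourier multipliers which are homogeneous of degree zero.
Such multipliers are bounded for the H\"older seminorm.
\end{proof}

\begin{lemma}[\bf Decay of the excess]\label{decay}
For every $M$ there are $\tau\in(0,1)$ and $\e_0>0$ with the following
property. If $B(x,\rho)\subset\Om$, $A\in SL(2)$, $|A|\leq M$ and
$e(x,\rho,A)\leq\e_0$, then
\[
e(x,\tau\rho,A')\leq\tau\,e(x,\rho,A)\quad\text{for some }A'\in SL(2).
\]
\end{lemma}

\begin{proof}
Let $\tau=2^{-n}$, with $n$ to be chosen, and suppose that no $\e_0$ works.
After scaling we get minimizers $u_k$ on $B_1$ and matrices $A_k\to A$ for
which the conclusion fails, while the excess
$\e_k^2:=e_k(0,1,A_k)$ of $u_k$ is positive and tends to zero. Choose
constants $a_k$ so that $w_k=(u_k-a_k-A_kx)/\e_k$ has mean zero. Along a
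subsequence, $w_k\to w$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$.

The constraint reads $\cof A_k:\na w_k=-\e_k\det\na w_k$, so $\cof A:\na w=0$.
By Taylor's formula and \eqref{growth},
\[
\big|\sigma(P)-\sigma(A_k)-D\sigma(A_k)[P-A_k]\big|\leq C_M\Phi(|P-A_k|),
\qquad P\in SL(2).
\]
Test \eqref{esh} for $u_k$ with a divergence free field, divide by $\e_k$, and
let $k\to\infty$. It follows that $w$ satisfies the hypotheses of
Lemma \ref{linear}(a). Thus $\|w\|_{C^2(B_{1/2})}\leq C_M$.

The matrix $A^{-1}\na w(0)$ has trace zero, so
\[
A_k':=A_k\exp\big(\e_kA^{-1}\na w(0)\big)\in SL(2).
\]
With $\ell_k(x)=a_k+\e_kw(0)+A_k'x$, we have
\[
(u_k-\ell_k)/\e_k\to w-w(0)-\na w(0)x\quad\text{in }L^2(B_1).
\]
The limit is bounded by $C_M|x|^2$ in $B_{1/2}$. Put
$\omega(\rho)=\limsup_k\e_k^{-2}e_k(0,\rho,A_k')$, so that
$\omega(\frac12)\leq C_M$. For each fixed $\rho\leq\frac14$,
Theorem \ref{cacc}, with $M+1$ in place of $M$, applies to $u_k$ and $\ell_k$
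when $k$ is large. It gives
\[
\omega(\rho)\leq\tfrac18\,\omega(2\rho)+C_M\rho^2 .
\]
By induction $\omega(2^{-n})\leq C_M'4^{-n}$, with $C_M'$ independent of $n$.
Choose $n$ with $C_M'2^{-n}<1$. Then $\omega(\tau)<\tau$, contrary to the
choice of $u_k$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{partial}]
Almost every point is an $L^m$-Lebesgue point of $\na u$ at which
$\det\na u=1$. Every such point lies in $\Om_0$.

Let $x_0\in\Om_0$, and let $M-1$ bound the corresponding matrices. Let
$\e_1\leq\e_0$ be small. There are $\rho$ and $A_0\in SL(2)$, with
$|A_0|\leq M-1$, such that $e(x,\rho,A_0)<\e_1$ for $x=x_0$, and hence for all
$x$ near $x_0$. For such $x$, Lemma \ref{decay} successively gives matrices
$A_n\in SL(2)$ with
\[
e(x,\tau^n\rho,A_n)\leq\tau^n\e_1,\qquad
|A_{n+1}-A_n|\leq2\tau^{-1}\tau^{n/2}\e_1^{1/2}.
\]
The second bound follows from the first by averaging over
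$B(x,\tau^{n+1}\rho)$. For small $\e_1$ it keeps $|A_n|\leq M$, so the
iteration does not stop. Thus the mean square oscillation of $\na u$ on
$B(x,t)$ is at most $C_Mt/\rho$, for all $t\leq\rho$ and all $x$ near $x_0$.
By Campanato's criterion, $\na u\in C^{0,1/2}$ in a neighbourhood of $x_0$.
This neighbourhood lies in $\Om_0$, so $\Om_0$ is open.
\end{proof}

\section{Derivation of Euler-Lagrange equations}

\begin{theorem}\label{main}
Let $\Om\subset\R^2$ be a bounded open set, let $m\geq2$, and let $L$ be
smooth and satisfy \eqref{growth} and \eqref{qc}. Let $u\in\mathcal A$ be any
local minimizer of $E[\cdot]$, with pressure $p$ given by \eqref{pressure}.
Then $u$ and $p$ are $C^\infty$ on an open set $\Om_0\subset\Om$ with
$|\Om\setminus\Om_0|=0$, and
\[
\div\big[DL(\na u)-p\cof\na u\big]=0\quad\text{at every point of }\Om_0 .
\]
Moreover,
\[
\div\big[(\na u)^tDL(\na u)-(L(\na u)+p)I\big]=0
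\quad\text{in }\mathcal D'(\Om).
\]
\end{theorem}

\begin{remark}
In the planar setting of \cite[Theorem 4.1]{CK}, assume also \eqref{qc}. The
pressure found there solves \eqref{EL} too, so on $\Om_0$ it differs from $p$
by a locally constant function. Hence the H\"older continuity of the
pressure, a hypothesis in \cite[Theorem 5.1]{CK}, always holds near almost
every point.
\end{remark}

\begin{remark}\label{sharp}
One cannot take $\Om_0=\Om$, as the well-known double covering example shows
(see \cite{BOP}). Let $u$ minimize $\int_{B_1}|\na u|^2$ among
area-preserving maps with the boundary values of
$u_0(re^{i\vartheta})=2^{-1/2}re^{2i\vartheta}$. Extended by $u_0$, the map $u$
is continuous and open. So it maps $B_1$ properly onto $B_{1/\sqrt2}$, with
degree two. If it were $C^1$ in $B_1$, it would be a covering map onto a
disc, and so would have degree one.
\end{remark}

\begin{proof}[\bf Proof of Theorem \ref{main}]
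The last assertion is \eqref{esh}. Let $\Om_0$ be the set of
Theorem \ref{partial}.

\step{Step 1: H\"older continuity of the pressure.}
By \eqref{esh}, $\Delta q=\div\div\sigma(\na u)$. Let
$\zeta\in C_0^\infty(\Om_0)$. On an open set where $\zeta=1$, the distribution
$q$ differs by a harmonic function from the singular integral
$\Delta^{-1}\div\div(\zeta\sigma(\na u))$. Hence
$q\in C^{0,1/2}_{\rm loc}(\Om_0)$.

\step{Step 2: Higher regularity.}
Suppose that $u\in C^{n,1/2}_{\rm loc}(\Om_0)$ and
$q\in C^{n-1,1/2}_{\rm loc}(\Om_0)$ for some $n\geq1$. Fix $x_0\in\Om_0$ and
put $A=\na u(x_0)$. Let $\zeta\in C_0^\infty(B(x_0,\rho))$ equal $1$ near
$x_0$, with $\rho$ small. Let $\pa_h$ denote a partial derivative of order
$n-1$ followed by a difference quotient of step $|h|\leq\rho$ in a direction
$e_i$. Set
\[
w=\zeta\,\pa_hu,\qquad Q=\zeta\,\pa_hq,\qquad T=\sigma(\na u)-qI .
\]
Since $\div T=0$ and $\det\na u=1$, we have
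\[
\div(\zeta\,\pa_hT)=(\pa_hT)\na\zeta,\qquad\zeta\,\pa_h\det\na u=0 .
\]
Expanding by the chain rule gives
\begin{equation}\label{dq}
\div(\mathbb B_h\na w-QI)=\div F_h,\qquad\mathbb C_h:\na w=g_h .
\end{equation}
On $B(x_0,\rho)$ the coefficients $\mathbb B_h$ and $\mathbb C_h$ are bounded
in $C^{0,1/2}$, uniformly in $h$ and $\rho$. They differ from $D\sigma(A)$ and
$\cof A$ by $O(\rho^{1/2})$. The data $F_h,g_h$ have compact support, and for
fixed $\rho$ they are bounded in $C^{0,1/2}$ uniformly in $h$.

Only the contribution of $(\pa_hT)\na\zeta$ to $F_h$ needs comment. We have
$\pa_hT=\pa_{x_i}\overline T_h$, where $\overline T_h$ is an average of
translates of a derivative of $T$ of order $n-1$. So $\overline T_h$ is
bounded in $C^{0,1/2}$, and
\[
(\pa_hT)\na\zeta=\pa_{x_i}(\overline T_h\na\zeta)
-\overline T_h\,\pa_{x_i}\na\zeta .
\]
The last term is uniformly bounded. It has integral zero, because the left
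side equals $\div(\zeta\,\pa_hT)$. By Bogovski\u{\i}'s formula it is the
divergence of a compactly supported field which is bounded in
$W^{1,4}\subset C^{0,1/2}$.

Now freeze the coefficients in \eqref{dq} and apply Lemma \ref{linear}(b).
Since $\sup|\na w|\leq C\rho^{1/2}[\na w]_{1/2}$, the error from freezing is
$O(\rho^{1/2})[\na w]_{1/2}$, and it is absorbed for small $\rho$. Thus
$[\na w]_{1/2}+[Q]_{1/2}$ stays bounded as $h\to0$. This shows that
$u\in C^{n+1,1/2}$ and $q\in C^{n,1/2}$ near $x_0$. By induction, $u$, $q$ and
$p$ are smooth in $\Om_0$.

\step{Step 3: The equations.}
For smooth $u$,
\[
\div\sigma(\na u)=\na\big(L(\na u)\big)+(\na u)^t\div DL(\na u).
\]
So \eqref{esh} and \eqref{pressure} give $(\na u)^t\div DL(\na u)=\na p$ in
$\Om_0$. Multiply by $(\na u)^{-t}=\cof\na u$ and use $\div\cof\na u=0$. We
obtain
\[
\div DL(\na u)=(\cof\na u)\na p=\div(p\cof\na u),
\]
which is \eqref{EL}.
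\end{proof}

\end{document}
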